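\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\poly}{poly}

\title{One-Quarter Approximate Nash Equilibria\\ in Polymatrix Games with Few Players}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes a $(1/4+\delta)$-approximate Nash equilibrium of a $k$-player polymatrix game of input length $L$ in time $(k/\delta)^{O(k/\delta)}\poly(L)$. For fixed $\delta$, this is polynomial for up to $O(\log L/\log\log L)$ players. In this range it halves the $(1/2+\delta)$ guarantee of Deligkas, Fearnley, Savani, and Spirakis, and it answers their question about games with a constant number of players. For any number of players, we compute in polynomial time a profile whose total regret is at most $1/4+\delta$ times the range of the social welfare.
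\end{abstract}

\tableofcontents

\section{Introduction}

A Nash equilibrium exists in every finite game~\cite{Nash}, but computing one is $\mathsf{PPAD}$-complete already for two players~\cite{DGP,CDT}. The usual relaxation scales the payoffs to $[0,1]$ and asks for an $\eps$-approximate Nash equilibrium, where each player's regret is at most $\eps$. With a fixed number of players, any constant $\eps$ can be reached in quasi-polynomial time~\cite{LMM}. Under the exponential-time hypothesis for $\mathsf{PPAD}$, some constant $\eps$ cannot be reached in polynomial time~\cite{Rub16}. The problem is to find out which constants can.

In unrestricted games, the answer deteriorates as players are added. Under the same hypothesis, every $\eps<1$ is out of reach for some constant number of players~\cite{DLWZ}. \emph{Polymatrix games} are the standard multiplayer model in which a uniform guarantee is possible. Each pair of players shares a bimatrix game. A player uses one strategy in all of her games and collects the sum of their payoffs. With payoff matrices $A^{ij}$, the regret of player $i$ at a profile $x=(x_1,\dots,x_k)$ is
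\[
\Reg_i(x)\coloneqq\max_{p_i}\ (p_i-x_i)^\top\sum_{j\ne i}A^{ij}x_j ,
\]
where $p_i$ ranges over her mixed strategies. The game is \emph{normalized} if each player's total payoff always lies in $[0,1]$. Bimatrix games are the case $k=2$.

\paragraph{The one-half frontier.}
Deligkas, Fearnley, Savani, and Spirakis~\cite{DFSS} showed that descent on the maximum regret reaches a $(1/2+\delta)$-approximate equilibrium of any normalized polymatrix game. For two players, one can do better by adjusting the point at which the descent stops. This approach has reached about $0.309$~\cite{TS,DFM,LL}. For symmetric bimatrix games, Soleymani, Jaillet, and Farina~\cite{SJF} obtained $1-1/\sqrt2+\delta\approx0.293$ from a sequence of zero-sum games.

These arguments are specific to two players. Deligkas et al.\ asked whether their guarantee can be improved when the number of players is constant. To our knowledge, the literature contains no guarantee below $1/2$ for unrestricted action sets, even with three players.

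\paragraph{Our contribution.}
We answer this question with the guarantee $1/4+\delta$. The constant does not depend on the number of players, and it is smaller than the two-player constants above.

The proof has two parts. First, for any weights on the players, a short sequence of zero-sum games produces a profile whose weighted average regret is about $1/4$. Second, we make this construction continuous in the weights. A fixed-point argument in dimension $k$ then supplies weights at which every player has regret about $1/4$. The dimension of this search does not depend on the number of actions.

We do not determine the optimal polynomial-time constant. For an unrestricted number of players, our polynomial-time result bounds only the sum of the regrets.

\subsection{Our Results}

All payoffs are rational, and $L$ denotes the input length.

\begin{theorem}[Main result]\label{thm:main}
Let $\delta\le 1/2$ be the reciprocal of a positive integer. There is a deterministic algorithm that, given a normalized polymatrix game with $k\ge2$ players, computes a $(1/4+\delta)$-approximate Nash equilibrium in time
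\[
(k/\delta)^{O(k/\delta)}\cdot\poly(L).
\]
\end{theorem}

The degree of the polynomial in $L$ is an absolute constant. The algorithm also applies to other models with bilinear payoffs.

\begin{corollary}\label{cor:classes}
For every fixed $\delta>0$, a $(1/4+\delta)$-approximate Nash equilibrium can be computed in polynomial time in each of the following classes of games with payoffs in $[0,1]$:
\begin{enumerate}
\item[(a)] polymatrix games with $O(\log L/\log\log L)$ players, including all bimatrix games;
\item[(b)] two-player Bayesian games with a bounded number of types, where the guarantee holds for every type;
\item[(c)] two-player extensive-form games with perfect recall.
\end{enumerate}
\end{corollary}

Our second theorem allows any number of players and needs no normalization. Let $W_{\max}$ and $W_{\min}$ be the largest and smallest sums of the players' payoffs over pure profiles.

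\begin{theorem}\label{thm:welfare}
For every fixed $\delta>0$, there is a polynomial-time algorithm that, given any polymatrix game, computes a profile $x$ with
\[
\sum_{i=1}^k\Reg_i(x)\le\Bigl(\frac14+\delta\Bigr)(W_{\max}-W_{\min}).
\]
\end{theorem}

In a normalized game, the average regret is therefore at most $1/4+\delta$. In a constant-sum game, the output is an exact equilibrium. Theorem~\ref{thm:welfare} thus extends the tractability of zero-sum polymatrix games~\cite{CCDP} to games that are only close to zero-sum.

\subsection{Technical Overview and Proof Strategy}

\paragraph{The tilted game.}
Fix nonnegative weights $\lambda_i$ that sum to one. Let $U(p,x)$ be the weighted average, over players $i$, of the payoff of $p_i$ against $x_{-i}$. The weighted regret of $x$ is $\max_p U(p,x)-U(x,x)$. Write $U=S+D$, where $S$ is symmetric and $D$ is skew-symmetric. The part $D$ is a zero-sum game, so the difficulty comes from $S$.

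We build the output $\bar x$ as an average of $T$ profiles $x^1,\dots,x^T$. Let $h=\frac1T\sum_{s<t}x^s$ be the part already built. We choose $x^t$ to be optimal in the zero-sum game with payoff
\[
D(p,x)+2S(p-x,h).
\]
The second term, the \emph{tilt}, is the derivative of the quadratic form of $S$ at $h$ in the direction $p-x$. The payoff is still skew-symmetric, so the game has value zero.

\paragraph{Where one quarter comes from.}
When we add the $T$ optimality conditions, the terms $S(x^t,h)$ assemble into the self-payoff $U(\bar x,\bar x)$. As $T$ grows, the remaining bound on the gain of a deviation $p$ takes the form
\[
\int_0^1(2s-1)\,S(p,x^{sT})\,ds .
\]
Since $S$ takes values in $[0,1]$, this is at most $\int_{1/2}^1(2s-1)\,ds=1/4$.

\paragraph{From weighted regret to maximum regret.}
We would like to raise the weights of players with large regret until the regrets balance. Brouwer's theorem would find such weights if $\bar x$ were continuous in $\lambda$, but solutions of linear programs can jump. Averaging the final outputs for nearby weights does not help, because a mixture of two exact equilibria can have regret $1/2$.

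The condition on a single stage, however, is affine in $x^t$, so it survives averaging. We therefore interpolate one stage at a time. Stage $t$ is solved on a grid of weights so fine that the earlier, already interpolated, stages barely change within a cell. The result is continuous in $\lambda$ and nearly satisfies every stage condition at every $\lambda$.

\section{Related Work}

For bimatrix games, polynomial-time guarantees fell from $3/4$~\cite{KPS} to $1/2$~\cite{DMP06}, $0.382$~\cite{DMP07}, $0.364$~\cite{BBM}, $0.3393+\delta$~\cite{TS}, and $1/3+\delta$~\cite{DFM}. Li and Li~\cite{LL} recently obtained $0.30954+\delta$. A refinement to $0.30919$ by Gondauri is reported in~\cite{TDF}. For symmetric equilibria of symmetric games, the guarantee $1/3+\delta$ of Kontogiannis and Spirakis~\cite{KS} was improved to $1-1/\sqrt2+\delta$ in~\cite{SJF}.

For polymatrix games with unboundedly many players, a small constant error is $\mathsf{PPAD}$-hard~\cite{Rub18}. This holds for every $\eps<2\sqrt{73}-17\approx0.088$, even with two actions per player~\cite{DFHM}. With two actions, error $0.191$ is achievable~\cite{KM}. For arbitrary action sets, the closest earlier work is~\cite{DFSS}. Guarantees for general multiplayer games are surveyed and improved in~\cite{TDF}. They start at $1/2+\delta$ for three players and tend to one.

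Our construction draws on several earlier ideas. From~\cite{SJF} we take the plan of averaging solutions of successive zero-sum games and summing the resulting inequalities. Our auxiliary games are different, and we use neither near-best-response sets nor a payoff floor. For two players with equal weights, our first stage is the zero-sum game $R-C$ of Bosse, Byrka, and Markakis~\cite{BBM}. Responding to accumulated past play is the idea behind fictitious play~\cite{Brown}. The weighted deviation payoff goes back to Nikaid\^o and Isoda~\cite{NI} and Rosen~\cite{Rosen}. Finding an equilibrium through a fixed point over weights on the agents is due to Negishi~\cite{Negishi}. Finally, Cai, Candogan, Daskalakis, and Papadimitriou~\cite{CCDP} showed that the marginals of a coarse correlated equilibrium solve a zero-sum polymatrix game. Each stage in the proof of Theorem~\ref{thm:welfare} takes marginals in the same way.

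\section{Preliminaries}

Player $i\in[k]$ has at most $n$ actions, and $Z_i$ is her simplex of mixed strategies. The set of profiles is $Z\coloneqq Z_1\times\dots\times Z_k$, viewed as a convex set of concatenated vectors. Pure profiles are its vertices. Averages of profiles are taken in $Z$, that is, player by player. Define the bilinear forms
\[
U_i(p,x)\coloneqq\sum_{j\ne i}p_i^\top A^{ij}x_j,
\qquad
U_\lambda\coloneqq\sum_{i=1}^k\lambda_iU_i\quad(\lambda\in\mathbb R^k_{\ge0}).
\]
In a normalized game, $0\le U_i(p,x)\le1$ for all $p,x\in Z$. This is the normalization of~\cite{DFSS}. A profile $x$ is an $\eps$-approximate Nash equilibrium if $\Reg_i(x)\le\eps$ for every $i$.

\begin{lemma}\label{lem:weighted}
For all $\lambda\in\mathbb R^k_{\ge0}$ and $x\in Z$,
\[
\sum_i\lambda_i\Reg_i(x)=\max_{p\in Z}U_\lambda(p,x)-U_\lambda(x,x).
\]
\end{lemma}

\begin{proof}
The term $U_i(p,x)$ depends on $p$ only through $p_i$. Hence all $k$ terms are maximized at once by a profile of best responses.
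\end{proof}

We use the minimax theorem, polynomial-time linear programming, and Brouwer's fixed-point theorem. The proof of Theorem~\ref{thm:welfare} also uses the following result.

\begin{lemma}[\cite{PR,JLB}]\label{lem:ce}
Given a polymatrix game, one can compute in polynomial time an exact correlated equilibrium with support of polynomial size. In particular, under this distribution on pure profiles, no player gains in expectation by switching to a fixed strategy.
\end{lemma}

\section{The Tilted Zero-Sum Game}\label{sec:tilted}

In this section, $Z\subset\mathbb R^d$ is any nonempty polytope given by rational linear constraints, and $U$ is any rational bilinear form on $\mathbb R^d$. Put
\[
S(p,x)\coloneqq\frac{U(p,x)+U(x,p)}2,
\qquad
D(p,x)\coloneqq\frac{U(p,x)-U(x,p)}2 .
\]
For $h\in\mathbb R^d$, the \emph{tilted game} has a maximizer choosing $p\in Z$, a minimizer choosing $x\in Z$, and payoff
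\begin{equation}\label{eq:tilted}
G_h(p,x)\coloneqq D(p,x)+2S(p,h)-2S(x,h).
\end{equation}
We call $x\in Z$ \emph{$\eta$-safe} for $G_h$ if $G_h(p,x)\le\eta$ for all $p\in Z$.

\begin{lemma}\label{lem:safe}
The $\eta$-safe points form a convex set. A $0$-safe point exists and, for rational $h$, can be computed in polynomial time.
\end{lemma}

\begin{proof}
The function $G_h$ is affine in each argument, which gives convexity. By the minimax theorem, the game has a value. Since $G_h(p,x)=-G_h(x,p)$, this value equals its own negative and is zero. An optimal strategy of the minimizer is therefore $0$-safe. It is found by the linear program obtained by dualizing the inner maximization in $\min_x\max_pG_h(p,x)$.
\end{proof}

Fix an even integer $T\ge2$. For a sequence $x^1,\dots,x^T\in Z$, write
\[
h^t\coloneqq\frac1T\sum_{s=1}^tx^s,
\qquad
\bar x\coloneqq h^T\in Z,
\qquad
c_t\coloneqq\frac{2t-T}{T^2},
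\]
with $h^0=0$. The coefficients satisfy
\begin{equation}\label{eq:coefficients}
\sum_{t=1}^Tc_t=\frac1T,
\qquad
\sum_{t:\,c_t>0}c_t=\frac1{T^2}\sum_{j=1}^{T/2}2j=\frac14+\frac1{2T}.
\end{equation}

\begin{lemma}\label{lem:identity}
For every such sequence and every $p\in Z$,
\begin{equation}\label{eq:identity}
U(p,\bar x)-U(\bar x,\bar x)
=\frac1T\sum_{t=1}^TG_{h^{t-1}}(p,x^t)
+\sum_{t=1}^Tc_tS(p,x^t)
-\frac1{T^2}\sum_{t=1}^TS(x^t,x^t).
\end{equation}
\end{lemma}

\begin{proof}
We average the three terms of \eqref{eq:tilted} over $t$. Bilinearity and the symmetry of $S$ give
\begin{align*}
\frac1T\sum_tD(p,x^t)&=D(p,\bar x),\\
\frac2T\sum_tS(p,h^{t-1})&=\frac2{T^2}\sum_s(T-s)S(p,x^s)=S(p,\bar x)-\sum_sc_sS(p,x^s),\\
\frac2T\sum_tS(x^t,h^{t-1})&=\frac2{T^2}\sum_{s<t}S(x^t,x^s)=S(\bar x,\bar x)-\frac1{T^2}\sum_tS(x^t,x^t).
\end{align*}
Add the first two lines and subtract the third. The claim follows from $D+S=U$ and $S(\bar x,\bar x)=U(\bar x,\bar x)$.
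\end{proof}

\begin{corollary}\label{cor:quarter}
Suppose that $0\le S\le\gamma$ on $Z\times Z$, and that $x^t$ is $\eta$-safe for $G_{h^{t-1}}$ for every $t$. Then
\[
\max_{p\in Z}U(p,\bar x)-U(\bar x,\bar x)\le\eta+\Bigl(\frac14+\frac1{2T}\Bigr)\gamma .
\]
\end{corollary}

\begin{proof}
The first term on the right of \eqref{eq:identity} is at most $\eta$, and the last is at most zero. In the middle sum, discard the terms with $c_t\le0$, bound $S$ by $\gamma$ in the others, and apply \eqref{eq:coefficients}.
\end{proof}

\section{Warm-up: The Fixed-Weight Algorithm}

When only one regret has to be controlled, it is enough to solve the tilted games in order.

\begin{algorithm}[ht]
\caption{Tilted Averaging}\label{alg:fixed}
\begin{algorithmic}[1]
\Require A polytope $Z$, a bilinear form $U$, and an even integer $T\ge2$
\State Set $h^0\coloneqq0$.
\For{$t=1,\dots,T$}
\State Compute a $0$-safe point $x^t$ for $G_{h^{t-1}}$.
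\State Set $h^t\coloneqq h^{t-1}+x^t/T$.
\EndFor
\State \Return $\bar x\coloneqq h^T$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:warmup}
For every fixed even $T\ge2$, Algorithm~\ref{alg:fixed} runs in polynomial time and has the following guarantees.
\begin{enumerate}
\item[(a)] In a normalized polymatrix game, taking $U=U_\lambda$ with rational $\lambda\ge0$ gives
\[
\sum_i\lambda_i\Reg_i(\bar x)\le\Bigl(\frac14+\frac1{2T}\Bigr)\|\lambda\|_1 .
\]
\item[(b)] In a symmetric bimatrix game $(A,A^\top)$ with $A\in[0,1]^{n\times n}$, let $Z$ be a single simplex and $U(p,x)=p^\top Ax$. Then $(\bar x,\bar x)$ is a symmetric $\bigl(\frac14+\frac1{2T}\bigr)$-approximate Nash equilibrium.
\end{enumerate}
\end{theorem}

\begin{proof}
The algorithm solves a constant number of linear programs in sequence. For (a), we have $0\le S\le\|\lambda\|_1$, so Corollary~\ref{cor:quarter} and Lemma~\ref{lem:weighted} apply. For (b), we have $0\le S\le1$, and both players have regret $\max_pU(p,\bar x)-U(\bar x,\bar x)$.
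\end{proof}

In the symmetric case, twelve zero-sum games give error $7/24<1-1/\sqrt2$. In part (a), the bound leaves open that a few players carry all of the regret. The next two sections deal with this.

\section{The Tilted Algorithm with Balanced Weights}

Fix a normalized $k$-player polymatrix game and $\delta$ as in Theorem~\ref{thm:main}. Define the integers
\[
T\coloneqq\frac2\delta,\qquad M\coloneqq\frac{64k^2}\delta .
\]
The weights $\lambda$ now range over the cube $[0,1]^k$. Let $S_i$, $D_i$, and $G^i_h$ be the objects of Section~\ref{sec:tilted} for the form $U_i$. The tilted game for $U_\lambda$ is then $G^\lambda_h\coloneqq\sum_i\lambda_iG^i_h$.

Stage $t$ uses the grid
\[
\Lambda_t\coloneqq\{0,\,M^{-t},\,2M^{-t},\dots,1\}^k .
\]
Let $\xi_1,\dots,\xi_k$ be independent and uniform on $[0,1)$. For $\lambda\in[0,1]^k$, let $[\lambda]_t\in\Lambda_t$ be the random grid point with coordinates $\lfloor M^t\lambda_i+\xi_i\rfloor/M^t$. Given a table $y^t\colon\Lambda_t\to Z$, we extend it to the cube by
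\begin{equation}\label{eq:interpolation}
x^t(\lambda)\coloneqq\mathbb E\,y^t([\lambda]_t)
=\sum_{v\in\Lambda_t}y^t(v)\prod_{i=1}^k\max\{0,\,1-M^t|\lambda_i-v_i|\}.
\end{equation}
This is multilinear interpolation, and the randomness serves only to describe it. The map $x^t$ is continuous, and the sum has at most $2^k$ nonzero terms. We put
\[
h^t(\lambda)\coloneqq\frac1T\sum_{s=1}^tx^s(\lambda),
\qquad
\bar x(\lambda)\coloneqq h^T(\lambda).
\]

Algorithm~\ref{alg:balanced} fills in the tables in order. It rounds each stored profile so that bit lengths do not grow from stage to stage.

\begin{algorithm}[ht]
\caption{Tilted Averaging with Balanced Weights}\label{alg:balanced}
\begin{algorithmic}[1]
\Require A normalized $k$-player polymatrix game and an accuracy $\delta$
\For{$t=1,\dots,T$}
\For{each $v\in\Lambda_t$}
\State Compute $h\coloneqq h^{t-1}(v)$ from the tables $y^1,\dots,y^{t-1}$.
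\State Compute a $0$-safe profile $z$ for $G^v_h$.
\State Round every probability in $z$ down to a multiple of $1/(5nM)$.
\State Give each player's lost mass to her first action, and store the result as $y^t(v)$.
\EndFor
\EndFor
\State \Return the profile $\bar x(v)$, $v\in\Lambda_{T+1}$, with the smallest maximum regret
\end{algorithmic}
\end{algorithm}

\section{Analysis of the Balanced Algorithm}

We first show that the interpolated profiles are nearly safe at every weight vector. We then locate weights at which all regrets are small, and derive the main results.

\subsection{Interpolation and One-Stage Error}

Every history $h=h^t(\lambda)$ is a sum of at most $T$ profiles divided by $T$. Hence $0\le S_i(q,h)\le1$ for all $q\in Z$. Since $|D_i|\le1/2$ on $Z\times Z$, we have
\begin{equation}\label{eq:bounded}
|G^i_h(p,x)|\le\frac52\qquad\text{for all }p,x\in Z .
\end{equation}

\begin{lemma}\label{lem:lipschitz}
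For every affine $f\colon Z\to[0,1]$, every stage $s$, and all $\lambda,\mu\in[0,1]^k$,
\[
|f(x^s(\lambda))-f(x^s(\mu))|\le M^s\|\lambda-\mu\|_1 .
\]
\end{lemma}

\begin{proof}
Since $f$ is affine, $f(x^s(\lambda))=\mathbb E\,f(y^s([\lambda]_s))$, and likewise for $\mu$. Use the same $\xi$ for both points. Their $i$th rounded coordinates differ with probability at most $M^s|\lambda_i-\mu_i|$. A union bound over $i$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:stage}
For every $t\in[T]$ and $\lambda\in[0,1]^k$, the profile $x^t(\lambda)$ is $(\delta/8)$-safe for $G^\lambda_{h^{t-1}(\lambda)}$.
\end{lemma}

\begin{proof}
Let $v$ be a grid point with positive weight in \eqref{eq:interpolation}, so that $\|\lambda-v\|_1\le kM^{-t}$. Write
\[
y=y^t(v),\qquad h=h^{t-1}(v),\qquad h'=h^{t-1}(\lambda).
\]
By the convexity in Lemma~\ref{lem:safe}, it suffices to show that $y$ is $(\delta/8)$-safe for $G^\lambda_{h'}$. Fix $p\in Z$.

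We begin with the rounding error. Let $z$ be the $0$-safe profile from which $y$ was obtained. Rounding moves each player's strategy by at most $1/(5M)$ in total variation. The two product distributions on pure profiles are therefore within $k/(5M)$ of each other. The function $G^v_h(p,\cdot)$ is affine, so its value at a profile is its expectation under the corresponding product distribution. By \eqref{eq:bounded}, its values lie in an interval of length $5k$. Hence
\begin{equation}\label{eq:rounding}
G^v_h(p,y)\le G^v_h(p,z)+\frac{k^2}M\le\frac{k^2}M .
\end{equation}

Next we compare the two histories. For $q\in Z$ and $s\le t-1$, apply Lemma~\ref{lem:lipschitz} to $f=S_i(q,\cdot)$. It gives
\[
|S_i(q,x^s(\lambda))-S_i(q,x^s(v))|\le M^{t-1}\cdot kM^{-t}=\frac kM .
\]
Summing over $s$ and dividing by $T$ yields $|S_i(q,h')-S_i(q,h)|\le k/M$. Taking $q=p$ and $q=y$, we obtain
\begin{equation}\label{eq:history}
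|G^i_{h'}(p,y)-G^i_h(p,y)|\le\frac{4k}M .
\end{equation}

Finally, \eqref{eq:bounded}, \eqref{eq:rounding}, and \eqref{eq:history} give
\begin{align*}
G^\lambda_{h'}(p,y)
&=G^v_h(p,y)+\sum_iv_i\bigl(G^i_{h'}(p,y)-G^i_h(p,y)\bigr)+\sum_i(\lambda_i-v_i)G^i_{h'}(p,y)\\
&\le\frac{k^2}M+\frac{4k^2}M+\frac{5k}{2M}
\le\frac{8k^2}M=\frac\delta8 .\qedhere
\end{align*}
\end{proof}

\subsection{Balancing the Regrets}

The symmetric part of $U_\lambda$ takes values in $[0,\|\lambda\|_1]$ on $Z\times Z$, and $1/(2T)=\delta/4$. Corollary~\ref{cor:quarter}, together with Lemmas~\ref{lem:weighted} and~\ref{lem:stage}, therefore gives
\begin{equation}\label{eq:all-weights}
\sum_i\lambda_i\Reg_i(\bar x(\lambda))\le\Bigl(\frac14+\frac\delta4\Bigr)\|\lambda\|_1+\frac\delta8
\qquad\text{for all }\lambda\in[0,1]^k .
\end{equation}
The proof of that corollary does not use rationality, so real weights are allowed here.

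\begin{lemma}\label{lem:balance}
There is $\lambda^*\in[0,1]^k$ such that $\Reg_i(\bar x(\lambda^*))\le1/4+\delta/2$ for every $i$.
\end{lemma}

\begin{proof}
Put $\theta=1/4+\delta/2$ and $r_i(\lambda)=\Reg_i(\bar x(\lambda))$. The map $\Phi\colon[0,1]^k\to[0,1]^k$ given by
\[
\Phi_i(\lambda)\coloneqq\min\bigl\{1,\max\{0,\ \lambda_i+r_i(\lambda)-\theta\}\bigr\}
\]
is continuous. By Brouwer's theorem, it has a fixed point $\lambda^*$. At this point,
\[
r_i(\lambda^*)<\theta\ \Longrightarrow\ \lambda^*_i=0,
\qquad
r_i(\lambda^*)>\theta\ \Longrightarrow\ \lambda^*_i=1 .
\]
The first implication gives $\sum_i\lambda^*_ir_i(\lambda^*)\ge\theta\|\lambda^*\|_1$. Comparing with \eqref{eq:all-weights}, we find $(\delta/4)\|\lambda^*\|_1\le\delta/8$, so $\|\lambda^*\|_1\le1/2$. Thus no coordinate of $\lambda^*$ equals one. By the second implication, $r_i(\lambda^*)\le\theta$ for every $i$.
\end{proof}

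\begin{lemma}\label{lem:grid}
There is $v\in\Lambda_{T+1}$ such that $\Reg_i(\bar x(v))\le1/4+\delta$ for every $i$.
\end{lemma}

\begin{proof}
Choose $v\in\Lambda_{T+1}$ with $\|v-\lambda^*\|_1\le kM^{-T-1}$, and write $x=\bar x(v)$ and $x^*=\bar x(\lambda^*)$. By Lemma~\ref{lem:lipschitz}, every affine $f\colon Z\to[0,1]$ satisfies $|f(x)-f(x^*)|\le k/M$. Thus the best-response payoffs of player $i$ against $x$ and $x^*$ differ by at most $k/M$. Changing one argument at a time also gives $|U_i(x,x)-U_i(x^*,x^*)|\le2k/M$. The two regrets therefore differ by at most $3k/M\le\delta/2$, and Lemma~\ref{lem:balance} applies.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:grid}, Algorithm~\ref{alg:balanced} returns a $(1/4+\delta)$-approximate Nash equilibrium.

The algorithm visits at most
\[
(T+1)(M^{T+1}+1)^k=(k/\delta)^{O(k/\delta)}
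\]
grid points. At each one, it combines at most $T2^k$ stored profiles. It then solves one linear program or evaluates $k$ regrets. Stored probabilities are multiples of $1/(5nM)$, and interpolation weights at grid points are multiples of $M^{-k(T+1)}$. Hence every linear program has size polynomial in $L$ and $k/\delta$. The time bound follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
By decreasing $\delta$, we may assume that it is as in Theorem~\ref{thm:main}. For (a), the bound $k=O(\log L/\log\log L)$ implies $k\log k=O(\log L)$, so the running time is polynomial.

For (b), we use the standard reduction, as in~\cite{DFSS}. Make each type of positive probability a separate player. Her payoff is the sum of her payoffs against the opponent's types, weighted by their conditional probabilities. This is a normalized polymatrix game with a bounded number of players. The regret of each player is the conditional regret of the corresponding type.

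For (c), use the sequence form~\cite{KMS}. The strategies of player $i$ are represented by a polytope $Z_i$ of realization plans. This polytope has a description of polynomial size, and a plan can be converted efficiently into a behavior strategy. Expected payoffs are bilinear in the two plans and lie in $[0,1]$. Run Algorithm~\ref{alg:balanced} on $Z=Z_1\times Z_2$, storing $z$ without rounding. Then \eqref{eq:rounding} is immediate, and no other step of the analysis uses that the $Z_i$ are simplices. For $k=2$ and fixed $\delta$, the algorithm solves a constant number of linear programs, including those that evaluate regrets. It therefore runs in polynomial time.
\end{proof}

For the last theorem, we need to replace the terms $S(p,x^t)$ in \eqref{eq:identity} by values of the social welfare. We do so by moving these terms into the stage game. That game is no longer zero-sum, but a correlated equilibrium of it suffices.

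\begin{proof}[Proof of Theorem~\ref{thm:welfare}]
Let $U=\sum_iU_i$, and define $S$, $D$, and $G_h$ as in Section~\ref{sec:tilted}. The social welfare $W(x)\coloneqq U(x,x)=S(x,x)$ lies in $[W_{\min},W_{\max}]$ for every $x\in Z$. Fix an even $T\ge1/(2\delta)$.

At stage $t$, put $h=h^{t-1}$ and $\tau=Tc_t$. Consider the game in which player $i$ receives $a_i^\top\bigl(b_i+\sum_{j\ne i}B^{ij}a_j\bigr)$ at the pure profile $a$, where
\[
B^{ij}\coloneqq\frac{\tau+1}2A^{ij}+\frac{\tau-1}2(A^{ji})^\top,
\qquad
b_i\coloneqq\sum_{j\ne i}\bigl(A^{ij}+(A^{ji})^\top\bigr)h_j .
\]
This is a polymatrix game, since $b_i$ can be added to every column of one of player $i$'s matrices. The sum over players of the payoff of $p_i$ against $a_{-i}$ is
\[
V(p,a)=D(p,a)+\tau S(p,a)+2S(p,h).
\]
Since $D(a,a)=0$, we have
\[
V(p,a)-V(a,a)=G_h(p,a)+\tau\bigl(S(p,a)-W(a)\bigr).
\]

Compute a correlated equilibrium $\sigma$ of this game by Lemma~\ref{lem:ce}. Let $x^t=\mathbb E_{a\sim\sigma}[a]$ be its profile of marginals, and let $w_t=\mathbb E_{a\sim\sigma}W(a)$. No player gains from a fixed deviation, so the last display has nonpositive expectation for every $p\in Z$. Both $G_h(p,\cdot)$ and $S(p,\cdot)$ are affine. Dividing by $T$, we obtain
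\[
\frac1TG_{h^{t-1}}(p,x^t)+c_tS(p,x^t)\le c_tw_t .
\]

After $T$ stages, output $\bar x$. Lemmas~\ref{lem:weighted} and~\ref{lem:identity} give
\begin{align*}
\sum_i\Reg_i(\bar x)
&\le\sum_tc_tw_t-\frac1{T^2}\sum_tW(x^t)\\
&=\sum_tc_t(w_t-W_{\min})-\frac1{T^2}\sum_t\bigl(W(x^t)-W_{\min}\bigr)\\
&\le\Bigl(\frac14+\frac1{2T}\Bigr)(W_{\max}-W_{\min}).
\end{align*}
The equality uses $\sum_tc_t=1/T$. The last step uses \eqref{eq:coefficients} and $W_{\min}\le w_t\le W_{\max}$. The algorithm makes a constant number of calls to Lemma~\ref{lem:ce}, so it runs in polynomial time.
\end{proof}

\section{Conclusion}

Error $1/4+\delta$ is achievable in polynomial time in polymatrix games with any fixed number of players. The actions are handled by zero-sum games, and the only nonconvex search is over one weight per player.

Two questions remain. The first is whether every player's regret can be brought to $1/4+\delta$ in time polynomial in $k$. Theorem~\ref{thm:warmup} does this for any prescribed weighted average of the regrets, but our method for balancing the weights is exponential in $k$. The second is the value of the optimal constant. Our analysis uses only the range of the symmetric part of the game, and we have no evidence that $1/4$ is best possible.

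\end{document}
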